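# The mutual information of extensive-rank matrix factorization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the inference of $XX^T$ in Gaussian noise, where $X$ is an $N\times K$ matrix with i.i.d. entries and $K$ is proportional to $N$. For every centered prior of finite variance and every signal-to-noise ratio, we show that the mutual information is a one-dimensional minimum of two terms. One is a scalar function of the prior. The other is the mutual information of the Gaussian model with side information, which we compute when $K\ge N$. We deduce the conjectured universality at low signal-to-noise ratio, show that it can only end in a first-order transition, and prove the conjectured rank-one formula for all ranks $K=o(N)$.

## 1. Introduction

Let $P$ be a law on $\mathbb R$ with mean $0$ and variance $1$. Let $X\in\mathbb R^{N\times K}$ have i.i.d. entries of law $P$ and rows $X_i$. We observe
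$$Y_{ij}=\sqrt{\lambda/N}\,X_i\cdot X_j+W_{ij}\quad(i<j),\qquad M=\sqrt h\,X+Z,$$
where $W$ and $Z$ have independent standard Gaussian entries. The main case is $h=0$. Set
$$I_N^P(\lambda,h)=\frac{I(X;Y,M)}{NK},\qquad \mathrm{MMSE}_N^P(\lambda)=\frac1{N^2K}\sum_{i\ne j}\mathbb E\operatorname{Var}(X_i\cdot X_j\mid Y)=4\,\partial_\lambda I_N^P(\lambda,0).$$
The letter $G$ in place of $P$ denotes the standard Gaussian prior. Let $i_P(r)$ and $e_P(r)=2i_P'(r)$ be the mutual information and the minimum mean-square error of the scalar channel $\sqrt r\,v+z$, with $v\sim P$.

### Previous results

**Fixed rank.** The limit is known [2, 6, 11], and Mourrat [13] identified it as the solution of a Hamilton–Jacobi equation. For $K=1$ and $h=0$ it is
$$\iota_P(\lambda)=\min_{0\le s\le1}\Big\{i_P(\lambda s)+\frac\lambda4(1-s)^2\Big\}.$$

**Growing rank.** The proof in [13] lets $K$ grow slowly. Reeves [18] obtained a matrix variational formula for $K=o(N^{1/20})$. Pourkamali, Barbier and Macris [17] conjectured that the limit is $\iota_P$ whenever $K=o(N)$. Barbier, Ko and Rahman [3] proved this for $K=o(\sqrt{\log N})$, under additional hypotheses on $P$.

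**Extensive rank, $K/N\to\alpha\in(0,\infty)$.** The Gaussian prior with $h=0$ is solved by rotational invariance [4, 12, 17]:
$$I_N^G(\lambda,0)\to\frac1{8\alpha}+\frac1{2\alpha}\iint\log|s-t|\,\nu(ds)\,\nu(dt),\tag{1}$$
where $\nu$ is the limiting spectral law of $Y/\sqrt N$. This limit is $C^1$ in $\lambda>0$. The limiting error $\mathrm{MMSE}^G(\lambda)$ is attained by a spectral estimator, the rotationally invariant estimator (RIE).

For other priors, the replica prediction of [9] is not exact in general [12]. Semerjian [20] conjectured that the Gaussian answer is universal. Barbier, Camilli, Ko and Okajima [1] showed that this fails at large $\lambda$ for discrete priors. From simulations, they conjectured that universality holds up to a "denoising–factorization" transition. To our knowledge, the limit had not been determined for any non-Gaussian prior at any $\lambda>0$.

### New results

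Define
$$d_P(\gamma)=\sup_{r\ge0}\Big\{i_P(r)-\tfrac12\log(1+\gamma+r)\Big\},\qquad \gamma_P(r)=\frac1{e_P(r)}-1-r .$$
In Theorems 1–3 we assume $K/N\to\alpha\in(0,\infty)$.

**Theorem 1.** *For every $P$ and all $\lambda,h\ge0$,*
$$I_N^P(\lambda,h)=\inf_{\gamma\ge0}\big\{I_N^G(\lambda,h+\gamma)+d_P(\gamma)\big\}+o(1).\tag{2}$$
*The infimum equals*
$$\min_{0\le r\le\lambda+h}\big\{i_P(r)+\tfrac12\log e_P(r)+I_N^G(\lambda,h+\gamma_P(r))\big\}.$$

*More generally, divide the rows into a fixed number $p$ of classes. Let class $k$ have $N_k$ rows, prior $P_k$ and side information $h_k$. Let $\lambda_{kl}\ge0$ be the signal-to-noise ratio (SNR) between classes $k$ and $l$. Then (2) holds with $\gamma\in[0,\infty)^p$ and with $\sum_k\frac{N_k}N d_{P_k}(\gamma_k)$ in place of $d_P(\gamma)$.*

The case $p=2$, $\lambda_{11}=\lambda_{22}=0$ is the dictionary-learning model $Y=\sqrt{\lambda/N}\,UV^T+W$.

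To describe the Gaussian term, take $P=G$. Let $y$ be the symmetric matrix with off-diagonal entries $Y_{ij}/\sqrt N$ and diagonal entries $\sqrt\lambda\,\alpha$. Put $m=M/\sqrt N$ and $\kappa=1+h$. For $a\in\mathbb R^{N\times K}$ and symmetric $q\succ aa^T$, set
$$\mathcal B(q,a)=\tfrac14\operatorname{Tr}(y-\sqrt\lambda q)^2+\tfrac\kappa2\operatorname{Tr}q-\sqrt h\operatorname{Tr}m^Ta-\tfrac\alpha2\log\det(q-aa^T)+\tfrac12\log\det\big(1+\lambda q-\tfrac{\lambda h}\kappa aa^T\big).$$

**Theorem 2.** *Let $\alpha\ge1$ and $h>0$. Then $\mathcal B$ is convex, $\frac1N\min\mathcal B$ converges in probability to a constant $b(\lambda,h)$, and*
$$I_N^G(\lambda,h)\to\frac12\log(1+h)+\frac{b(\lambda,h)-b(0,h)}{2\alpha}.$$
*Consequently, for $\alpha\ge1$, the limit of $I_N^P$ exists for every $P$.*

For $\alpha<1$ and $h>0$ we do **not** prove that the prior-independent quantity $I_N^G(\lambda,h)$ converges. Theorem 1 does not need this, but the threshold in the next theorem could then depend on the subsequence.

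Let $\lambda_1(P)=\sup\{\lambda:\iota_P(\lambda)=\lambda/4\}$ be the rank-one threshold. It is positive for sub-Gaussian $P$, and equals $1$ for uniform signs [6]. We measure recovery of the factor $X$ by
$$\mathsf o(\lambda)=\lim_{h\downarrow0}\limsup_N\frac1{NK}\sum_{i,\mu}\mathbb E\big[\mathbb E[X_{i\mu}\mid Y,M]^2\big].$$

**Theorem 3.** *Let $P$ be sub-Gaussian. If $\alpha<1$, pass to any subsequence along which $I_N^G$ converges pointwise; such subsequences exist by equicontinuity. There is $\lambda_c\in[\lambda_1(P),\infty]$ with the following properties.*

1. *For $0<\lambda<\lambda_c$, the limits of $I_N^P(\lambda,0)$ and $\mathrm{MMSE}_N^P(\lambda)$ are the Gaussian ones, the RIE is asymptotically Bayes-optimal, and $\mathsf o(\lambda)=0$.*
2. *For $\lambda>\lambda_c$, the limiting mutual information is strictly smaller than (1). Moreover $\limsup_N\mathrm{MMSE}_N^P(\lambda)\le\mathrm{MMSE}^G(\lambda)-c$ and $\mathsf o(\lambda)\ge c$, with $c>0$ uniform over bounded sets of $\lambda>\lambda_c$. Thus both quantities jump at $\lambda_c$.*
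3. *If $P$ has finite support, then $\lambda_c<\infty$.*

In particular, for every $\alpha$, universality holds along the full sequence when $\lambda<\lambda_1(P)$.

**Theorem 4.** *If $1\le K=o(N)$, then $I_N^P(\lambda,0)\to\iota_P(\lambda)$ for every $P$ and $\lambda$.*

### Method

We replace the rows of $X$ by Gaussian rows, one at a time.

- Away from phase transitions, a posterior mean is close to a Lipschitz function of the data (§2).
- Linear regression with a Lipschitz, exchangeable design obeys a Hamilton–Jacobi equation, which we solve by the weak-solution argument of [13] (§3).
- Adding a row to the matrix model is asymptotically such a regression (§4).
- Submodularity shows that all rows can be given the same $\gamma$ (§5).

The quantity $\gamma_P$ and the resolvent form of the covariance in §3 are familiar from expectation-consistent inference [14]. Our proof of that form was suggested by the identity for resolvents under the free difference quotient [22]. Section 4 uses Gaussian localization as in [7], and Stein kernels along the heat flow as in [10].

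## 2. Preliminaries

We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_1$ for the Euclidean (Frobenius), operator and trace norms, and $\mathcal H$ for differential entropy. Scalars added to matrices are multiples of the identity. The letters $z,z'$ denote independent standard Gaussian vectors. Constants $C,c$ do not depend on $N$. We often use that when concave functions converge, their derivatives converge wherever the limit is differentiable.

Besides the Gaussian Poincaré and Talagrand inequalities, we use three standard facts.

**(F1)** [8, 19] Let $\mathsf I(H)=I(v;H^{1/2}v+z)$. Let $S$ be the posterior covariance of $v$, and $\bar S=\mathbb ES$. Then $\nabla\mathsf I=\bar S/2$, and the derivative of $\bar S$ in the direction $\Delta$ is $-\mathbb E[S\Delta S]$. In particular $\mathsf I$ is concave and $\bar S$ is nonincreasing.

**(F2)** If two laws on $\mathbb R^d$ with finite second moments are convolutions with the standard Gaussian, their entropies differ by at most $\sqrt d$ times their $W_2$ distance. This is the HWI inequality [15], since both Fisher informations are at most $d$.

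**(F3)** [16] If $\Theta$ is a Lipschitz matrix-valued function and $\omega,\omega'$ are independent standard Gaussian vectors, then $\mathbb E\|\Theta(\omega)-\mathbb E\Theta\|_1\le\frac\pi2\mathbb E\|\partial_{\omega'}\Theta(\omega)\|_1$.

Call $P$ *regular* if it is the image of $N(0,1)$ under a smooth map that has positive derivative and is affine near $\pm\infty$. Regular priors are $W_2$-dense among laws of mean $0$ and variance $1$. A regular prior has a smooth positive density with Gaussian tails. It therefore has a bounded Stein kernel $\tau$, meaning $\mathbb E[v\phi(v)]=\mathbb E[\tau(v)\phi'(v)]$, and $\mathbb E\tau=1$. It also has finite Fisher information, which we bound by $1+\bar\gamma$.

Write $\mathsf I_P$ for $\mathsf I$ when $v\sim P^{\otimes K}$. For regular $P$, the van Trees inequality and comparison with the linear estimator give
$$(H+1+\bar\gamma)^{-1}\preceq\bar S\preceq(H+1)^{-1}.\tag{3}$$
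Hence $\gamma_P\le\bar\gamma$, and $\mathsf I_P$ is $\frac12$-Lipschitz in trace norm.

**Lemma 5.** *For every $P$, the function $\gamma_P$ is continuous and nondecreasing, $\gamma_P(0)=d_P(0)=0$, and*
$$i_P(r)=\min_{\gamma\ge0}\big\{\tfrac12\log(1+r+\gamma)+d_P(\gamma)\big\},$$
*with the minimum attained at $\gamma=\gamma_P(r)$.*

*Proof.* By (F1), $e_P'\le-e_P^2$, so $\gamma_P'\ge0$. (This is a form of Costa's inequality [5].) The $r$-derivative of $i_P(r)-\frac12\log(1+\gamma+r)$ has the sign of $\gamma-\gamma_P(r)$. So the supremum defining $d_P(\gamma_P(r))$ is attained at $r$. ∎

**Lemma 6 (Lipschitz denoisers).** *Let $\xi\in\mathbb R^d$ be square integrable. Let $\mathsf e(t)$ be the minimum mean-square error of $\xi$ given $\sqrt t\,\xi+z$, and let $y=\xi+z$. For $\varepsilon\in(0,1)$ there is a $(1/\varepsilon)$-Lipschitz map $f$ such that*
$$\mathbb E\big|f(y)-\mathbb E[\xi\mid y]\big|^2\le2\big(\mathsf e((1-\varepsilon)^2)-\mathsf e(1)\big)+\varepsilon\,\mathbb E|\xi|^2 .$$
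*The map $f$ commutes with every orthogonal map that preserves the law of $\xi$.*

*Proof.* The function $\mathcal L(y)=\log\mathbb E_\xi e^{y\cdot\xi-|\xi|^2/2}$ is convex, and $g=\nabla\mathcal L(y)$ is the posterior mean. Let $f(y)$ minimize $p\mapsto\mathcal L(y-\varepsilon p)+\frac\varepsilon2|p|^2$. This is the gradient of the Moreau envelope of $\mathcal L$, so it is $(1/\varepsilon)$-Lipschitz and equivariant. By convexity and minimality,
$$\mathcal L(y)-\varepsilon g\cdot f+\tfrac\varepsilon2|f|^2\le\mathcal L(y-\varepsilon g)+\tfrac\varepsilon2|g|^2 .$$
Equivalently, $\frac\varepsilon2|f-g|^2\le\mathcal L(y-\varepsilon g)-\mathcal L(y)+\varepsilon|g|^2$.

Let $F(t)$ be the relative entropy of $\sqrt t\,\xi+z$ with respect to $z$. It is convex, with $F'=\frac12(\mathbb E|\xi|^2-\mathsf e)$ and $F(1)=\mathbb E\mathcal L(y)$. Since $\mathbb Ee^{\mathcal L(z)}=1$, Jensen's inequality and the Gibbs variational principle give
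$$\mathbb E\mathcal L(y-\varepsilon g)\le\mathbb E\mathcal L((1-\varepsilon)\xi+z)\le F((1-\varepsilon)^2).$$
With $\eta=\mathsf e((1-\varepsilon)^2)-\mathsf e(1)$, convexity gives
$$F(1)-F((1-\varepsilon)^2)\ge(\varepsilon-\varepsilon^2/2)(\mathbb E|g|^2-\eta).$$
Therefore $\frac\varepsilon2\mathbb E|f-g|^2\le\varepsilon\eta+\frac{\varepsilon^2}2\mathbb E|g|^2$. ∎

## 3. Regression with a Lipschitz exchangeable design

Call a random $K\times K$ matrix $B$ *$L$-admissible* if:

- $0\preceq B\preceq L$;
- its law is invariant under conjugation by permutation matrices;
- $B=B(\omega)$ for a standard Gaussian vector $\omega$ of any dimension, with $|B(\omega)-B(\omega')|\le LK^{-1/2}|\omega-\omega'|$.

**Proposition 7.** *Let $P$ be regular and $L$ fixed. For any sequence of $L$-admissible matrices,*
$$\mathbb E\,\mathsf I_P(B)=\min_{0\le\gamma\le\bar\gamma}\big\{\tfrac12\mathbb E\log\det(B+1+\gamma)+Kd_P(\gamma)\big\}+o(K).$$

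*Proof.* The functions $\Phi_K(t,h)=\frac1K\mathbb E\,\mathsf I_P(tB+h)$ are concave and uniformly Lipschitz on $[0,1]\times[0,\infty)$. Passing to a subsequence, assume that $\Phi_K\to\Phi$ and that the mean spectral law of $B$ converges to $\mu$.

Fix $t$ and put $H=tB+h$. Write $\mathbb E_0$ for expectation given $\omega$. Let $S$ be the posterior covariance, $\bar S=\mathbb E_0S$ and $\tilde S=S-\bar S$.

*Step 1: linear statistics of $S$ concentrate.* Let $h>0$ be a point where $\Phi(t,\cdot)$ is differentiable. We claim that
$$\theta_K(h):=\frac1K\,\mathbb E\sup_{\|U\|\le1}\mathbb E_0|\operatorname{Tr}U\tilde S|\to0 .$$
Given $\omega$, apply Lemma 6 to $\xi=H^{1/2}v$, and set $\hat v=H^{-1/2}f$. Write $\langle v\rangle$ for the posterior mean. Since $(1-\varepsilon)^2H\succeq H-C\varepsilon$,
$$\tfrac1K\mathbb E|\hat v-\langle v\rangle|^2\le C\big(\partial_h\Phi_K(t,h-C\varepsilon)-\partial_h\Phi_K(t,h)+\varepsilon\big).$$
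The right side vanishes as $K\to\infty$ and then $\varepsilon\to0$.

Given $\omega$, the vector $v-\hat v$ is a $C_\varepsilon$-Lipschitz function of Gaussian variables. By the Poincaré inequality, $(v-\hat v)^TU(v-\hat v)$ has variance at most $C_\varepsilon K$, and hence so does its posterior mean. That posterior mean differs from $\operatorname{Tr}US$ by at most $|\hat v-\langle v\rangle|^2$. The claim follows. Note also that $\theta_K\le2$.

*Step 2: $\bar S$ is a resolvent of $B$.* Restrict $h$ to a bounded interval, and let $\Theta=\bar S^{-1}-tB$. By (3), $1\preceq\Theta\preceq C$. Put $\Delta=t\,\partial_{\omega'}B$. By (F1),
$$\partial_{\omega'}\Theta=\bar S^{-1}\,\mathbb E_0[S\Delta S]\,\bar S^{-1}-\Delta=\bar S^{-1}\,\mathbb E_0[\tilde S\Delta\tilde S]\,\bar S^{-1},$$
where $\Delta$ is held fixed under $\mathbb E_0$. So (F3) gives
$$\mathbb E\|\Theta-\mathbb E\Theta\|_1\le C\,\mathbb E\big\|\mathbb E_0[\tilde S\Delta\tilde S]\big\|_1.\tag{4}$$
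Given $\omega$, the matrix $\Delta$ is centered Gaussian with covariance operator at most $L^2/K$. For a linear map $\mathcal M$ on matrices and a fixed matrix $U$, it follows that
$$\mathbb E_{\omega'}\|\mathcal M\Delta\|_1\le L\|\mathcal M\|_{\rm HS},\qquad\mathbb E_{\omega'}\|U\Delta U\|_1\le LK^{-1/2}\|U\|_1|U|.\tag{5}$$
The first bound uses $\|\cdot\|_1\le\sqrt K|\cdot|$. The second uses the singular value decomposition of the left factor.

Let $\beta(h)=\frac1K\mathbb E|\tilde S|^2$. By (F1), $\beta\le-2\partial_h^2\Phi_K$, so $\int\beta\,dh\le1$. For $\ell\ge1$, split the expectation $\mathbb E_0$ in (4) according to the event $\mathcal E=\{|\tilde S|^2\le\ell K\}$.

On $\mathcal E^c$, use the second bound in (5), Hölder's inequality and $\mathbb E\|\tilde S\|_1^4\le CK^4$. This part contributes at most $CK\beta^{1/2}(\beta/\ell)^{1/4}$.

On $\mathcal E$, use the first bound with $\mathcal M\Delta=\mathbb E_0[1_{\mathcal E}\tilde S\Delta\tilde S]$. Let $(\tilde S',\mathcal E')$ be an independent copy given $\omega$. Then
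$$\|\mathcal M\|_{\rm HS}^2=\mathbb E_0\big[1_{\mathcal E}1_{\mathcal E'}(\operatorname{Tr}\tilde S\tilde S')^2\big]\le\ell K\,\mathbb E_0|\operatorname{Tr}\tilde S\tilde S'|.$$
Split $\tilde S'$ spectrally into a part of operator norm at most $\ell^2$ and a part of trace norm at most $|\tilde S'|^2/\ell^2$. Since $S\succeq0$ and $\bar S\preceq1$, we have $\mathbb E_0|\operatorname{Tr}U\tilde S|\le2\|U\|_1$ for fixed symmetric $U$. Hence $\mathbb E|\operatorname{Tr}\tilde S\tilde S'|\le K(\ell^2\theta_K+2\beta/\ell^2)$. Altogether,
$$\tfrac1K\mathbb E\|\Theta-\mathbb E\Theta\|_1\le C\beta^{3/4}\ell^{-1/4}+C(\ell^3\theta_K+\beta/\ell)^{1/2}.$$
Integrate in $h$, let $K\to\infty$, and then let $\ell\to\infty$. The left side tends to $0$ in $L^1_{\rm loc}(dh)$.

By permutation invariance, $\mathbb E\Theta$ is a scalar $\kappa_K\in[1,C]$ plus a bounded rank-one matrix. Thus $\frac1K\mathbb E\|\bar S-(tB+\kappa_K)^{-1}\|_1\to0$ in $L^1_{\rm loc}(dh)$. By (F1), for almost every $(t,h)$ there is $\kappa\ge1$ such that
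$$\partial_h\Phi=\frac12\int\frac{\mu(db)}{tb+\kappa},\qquad\partial_t\Phi=\frac12\int\frac{b\,\mu(db)}{tb+\kappa}.\tag{6}$$

*Step 3: the Hamilton–Jacobi equation.* Eliminating $\kappa$ from (6) gives $\partial_t\Phi=\Xi_t(\partial_h\Phi)$, where $\Xi_t$ is defined on an interval and
$$\Xi_t'=\frac{\int b\,(tb+\kappa)^{-2}\mu(db)}{\int(tb+\kappa)^{-2}\mu(db)}\in[0,L].$$
The $\kappa$-derivative of this weighted mean is the weighted covariance of $b$ and $-2/(tb+\kappa)$, which is nonnegative. The first expression in (6) decreases in $\kappa$. So $\Xi_t$ is concave.

Define
$$\hat\Phi(t,h)=\min_{0\le\gamma\le\bar\gamma}\Big\{\frac12\int\log(tb+h+1+\gamma)\,\mu(db)+d_P(\gamma)\Big\}.$$
This function is Lipschitz and concave. It satisfies (6) wherever it is differentiable, because each function inside the minimum does. By Lemma 5, $\hat\Phi(0,\cdot)=i_P=\Phi(0,\cdot)$.

The function $w=|\Phi-\hat\Phi|$ satisfies $\partial_tw=\mathsf c\,\partial_hw$ almost everywhere, with
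$$\mathsf c=\int_0^1\Xi_t'\big(s\,\partial_h\Phi+(1-s)\,\partial_h\hat\Phi\big)\,ds\in[0,L].$$
Since $\Xi_t$, $\Phi$ and $\hat\Phi$ are concave, $\mathsf c$ is nondecreasing in $h$. Integration by parts gives $\int_0^R\mathsf c\,\partial_hw\,dh\le L\,w(t,R)$. Therefore $t\mapsto\int_0^{R-Lt}w\,dh$ is nonincreasing for every $R>L$. It vanishes at $t=0$, so $\Phi=\hat\Phi$. Evaluate at $(t,h)=(1,0)$. ∎

## 4. Adding one row

In this section a *model* has $n\in\{N-1,N\}$ rows and $K\sim\alpha N$ columns. Its entries are independent, and those of each row have a common law from a fixed finite list of regular priors. The SNRs $\lambda_{ij}$ and $h_i$ may depend on the indices and lie in a fixed interval $[c,C]$ with $c>0$.

Let $\mathcal Y$ be the data and $\langle\cdot\rangle=\mathbb E[\,\cdot\mid\mathcal Y]$. Put
$$x=X/\sqrt N,\qquad a=\langle x\rangle,\qquad\tilde x=x-a,\qquad q=\langle xx^T\rangle,\qquad\Gamma=q-aa^T .$$
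Let $\mathsf m_N(\delta)$ be the value of $\frac1N\mathbb E(|x-a|^2+|xx^T-q|^2)$ after adding $\delta$ to every SNR. It is bounded and nonincreasing in $\delta$. A sequence of models is *stable* if
$$\lim_{\delta\downarrow0}\limsup_N\big(\mathsf m_N(-\delta)-\mathsf m_N(\delta)\big)=0.$$
We assume stability throughout this section.

The norm $\|x\|$ has bounded moments of all orders. For a suitable constant $\rho$, both $\|x\|^2$ and $\langle\|x\|^2\rangle$ are at most $\rho^2$ outside an event of exponentially small probability.

We write $U\approx U'$ when $\mathbb E|U-U'|^2=o(N)$. This relation is preserved by conditional expectations. By Hölder's inequality, it is also preserved by products of matrices whose operator norms have bounded moments of all orders.

**Lemma 8.** *For every $\eta>0$ there is $L$ such that, for large $N$, there are $LN^{-1/2}$-Lipschitz functions $\hat a,\hat\Gamma$ of $\mathcal Y$ satisfying*
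$$\|\hat a\|\le\rho,\qquad0\preceq\hat\Gamma\preceq\rho^2,\qquad\mathbb E|\hat a-a|^2+\mathbb E|\hat\Gamma-\Gamma|^2\le\eta N.$$
*Under permutations of the $K$ columns, $\hat a$ is equivariant and $\hat\Gamma$ is invariant.*

*Proof.* Apply Lemma 6 to the vector $\xi$ of noiseless observations. Its coordinates are $\sqrt{N\lambda_{ij}}\,(xx^T)_{ij}$ and $\sqrt{Nh_i}\,x_{i\mu}$. The error in that lemma is at most $CN^2(\mathsf m_N(-C\varepsilon)-\mathsf m_N(0)+\varepsilon)$.

Rescaling the coordinates gives Lipschitz approximations of $a$ and of the off-diagonal part of $q$. For the diagonal of $q$ use the constant $K/N$, at squared cost $O(1)$. Call the resulting matrix $\hat q$. Project the approximation of $a$ onto $\{\|\cdot\|\le\rho\}$ to get $\hat a$. Then project $\hat q-\hat a\hat a^T$ onto $\{0\preceq\cdot\preceq\rho^2\}$ to get $\hat\Gamma$. Both projections are equivariant contractions. ∎

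Now add an independent row $v\sim P^{\otimes K}$, with $P$ regular. It is observed through
$$\Lambda xv+z\qquad\text{and}\qquad\sqrt h\,v+z',\tag{7}$$
where $\Lambda$ is a deterministic diagonal matrix. Both $\Lambda$ and $h\ge0$ are bounded and may depend on $N$. Let
$$\mathcal G=\sigma(\mathcal Y,v,\Lambda xv+z),\qquad D=\operatorname{diag}(\tau(v_\mu)).$$

**Lemma 9.** $\mathbb E[\tilde x\mid\mathcal G]\approx0$ *and* $\mathbb E[\tilde xD\tilde x^T\mid\mathcal G]\approx\Gamma$.

*Proof.* Let $M^\delta=\sqrt\delta X+Z'$ with fresh Gaussian noise $Z'$. Let $a_\delta$ and $S_\delta$ be the mean and covariance tensor of $x$ given $(\mathcal Y,M^\delta)$. Let $a_\delta'$ and $S'_\delta$ be those given $(\mathcal G,M^\delta)$. By (F1),
$$\int_0^\infty\mathbb E|a'_\delta-a_\delta|^2d\delta\le\frac2N\,I(X;v,\Lambda xv+z\mid\mathcal Y)\le C,\qquad\int_0^\infty\mathbb E|S_\delta|^2d\delta\le\frac{\mathbb E|x|^2}N\le C.$$
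Choose $\delta\in[N^{-1/4},2N^{-1/4}]$ at which both integrands are at most $CN^{1/4}$.

For a covariance tensor $S$, write $[S]_D$ for the matrix with entries $\sum_\mu D_{\mu\mu}S_{i\mu,j\mu}$. Stability gives $a_\delta\approx a$ and $[S_\delta]_1\approx\Gamma$. Hence $a'_\delta\approx a$, which proves the first claim.

The diagonal entries of $D-1$ are bounded, centered, independent, and independent of $S_\delta$. So
$$\mathbb E\big|[S_\delta]_D-[S_\delta]_1\big|^2\le C\,\mathbb E|S_\delta|^2=o(N).$$
Gaussian integration by parts in $Z'$ gives
$$\mathbb E\big[[S'_\delta]_D-[S_\delta]_D\mid\mathcal G\big]=(\delta N)^{-1/2}\,\mathbb E\big[(a'_\delta-a_\delta)DZ'^T\mid\mathcal G\big].$$
Since $\mathbb E[\|Z'\|^2\mid\mathcal G]\le CN$, the right side has mean square at most $CN^{1/4}/\delta=o(N)$. Finally,
$$\mathbb E[\tilde xD\tilde x^T\mid\mathcal G]=\mathbb E\big[[S'_\delta]_D+(a'_\delta-a)D(a'_\delta-a)^T\mid\mathcal G\big]\approx\Gamma.\qquad∎$$

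Let $\Delta_P(h)$ be the increase in the unnormalized mutual information caused by adding the row.

**Proposition 10.** *With $\Sigma=1+\Lambda\Gamma\Lambda$ and $B=a^T\Lambda\Sigma^{-1}\Lambda a$,*
$$\Delta_P(h)=\tfrac12\mathbb E\log\det\Sigma+\mathbb E\,\mathsf I_P(B+h)+o(N).$$

*Proof.* Put $A=\Lambda\tilde x$ and $y_1=Av+z$. For $s\ge1$, let $y_s$ be $y_1$ plus independent $N(0,s-1)$ noise. Its covariance given $\mathcal Y$ is $\Sigma_s=s+\Lambda\Gamma\Lambda$. Let $p_s(y\mid v)$ be its density given $(v,\mathcal Y)$, and let $\psi_s=-\nabla_y\log p_s$.

Let $\mathcal D$ be the expected relative entropy of $p_1(\cdot\mid v)$ with respect to $N(0,\Sigma)$. We first show that $\mathcal D=o(N)$. De Bruijn's identity and $\Sigma_s\succeq s$ give
$$\mathcal D=\frac12\int_1^\infty\mathbb E|\psi_s-\Sigma_s^{-1}y_s|^2ds\le\frac12\int_1^\infty\big(\mathbb E\,\psi_s^T\Sigma_s\psi_s-n\big)\frac{ds}s.\tag{8}$$
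Integration by parts in $y$ gives $\mathbb E\,\psi_s^T\Sigma_s\psi_s=\mathbb E\operatorname{Tr}(\Sigma_s\nabla_y\psi_s)$ and $\mathbb E\,y_s\cdot\psi_s=n$. Expand the second identity by integrating by parts in the Gaussian noise and in $v$:
$$n=\mathbb E\operatorname{Tr}\big((s+ADA^T)\nabla_y\psi_s\big)+\mathbb E\operatorname{Tr}(DA^T\nabla_v\psi_s).$$
Subtracting,
$$\mathbb E\,\psi_s^T\Sigma_s\psi_s-n=\mathbb E\operatorname{Tr}\big((\Lambda\Gamma\Lambda-ADA^T)\nabla_y\psi_s\big)-\mathbb E\operatorname{Tr}(DA^T\nabla_v\psi_s).$$
The derivatives of $\psi_s$ are functions of $\mathcal G$ and of independent noise. So we may condition their coefficients on $\mathcal G$. By Lemma 9, the last expression is at most $o(\sqrt N)\,(\mathbb E|\nabla_{y,v}\psi_s|^2)^{1/2}$, uniformly in $s$.

Let $\partial$ be any partial derivative in $y$ or $v$. Both $p_s$ and $\partial p_s$ solve the heat equation in $y$, so
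$$\frac d{ds}\int\frac{(\partial p_s)^2}{p_s}\,dy=-\int p_s\,|\nabla_y\partial\log p_s|^2\,dy .$$
Summing over $\partial$ and integrating in $s$,
$$\int_1^\infty\mathbb E|\nabla_{y,v}\psi_s|^2ds\le\mathbb E|\nabla_{y,v}\log p_1|^2\le\mathbb E|z|^2+\mathbb E|A^Tz|^2\le CN.$$
The Cauchy–Schwarz inequality in (8) now gives $\mathcal D=o(N)$.

By the chain rule, $\Delta_P(h)$ is the entropy of the observations (7) given $\mathcal Y$, minus $\mathcal H(z,z')$. These observations are $(\Lambda av+y_1,\sqrt hv+z')$. Replace $y_1$ by $\Sigma^{1/2}z$. By Talagrand's inequality, applied given $(v,\mathcal Y)$, their law given $\mathcal Y$ moves by an expected $W_2$ distance of at most $(2\mathcal D\,\mathbb E\|\Sigma\|)^{1/2}=o(\sqrt N)$. By (F2), the entropy changes by $o(N)$. After the replacement, the entropy minus $\mathcal H(z,z')$ is exactly $\frac12\mathbb E\log\det\Sigma+\mathbb E\,\mathsf I_P(B+h)$. ∎

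**Corollary 11.** $\displaystyle\Delta_P(h)=\min_{0\le\gamma\le\bar\gamma}\{\Delta_G(h+\gamma)+Kd_P(\gamma)\}+o(N)$.

*Proof.* By regularity, $X$ is an entrywise Lipschitz image of a Gaussian matrix. Generate the data from the projection of $x$ onto $\{\|\cdot\|\le\rho\}$ instead of from $x$. This changes them only on an exponentially unlikely event, and makes them a $C$-Lipschitz function of Gaussian variables.

Evaluate $\hat a$ and $\hat\Gamma$ from Lemma 8 on these data, and use them in the definition of $B$. We obtain an admissible matrix $\hat B$ with $\mathbb E\|B-\hat B\|_1\le C\sqrt\eta\,N+o(N)$. Apply Proposition 7 to $\hat B+h$ and let $\eta\to0$. Its conclusion then holds for $B+h$.

Now apply Proposition 10 to $P$ and to $G$. The matrices $\Sigma$ and $B$ do not depend on the prior of the new row, and $\mathsf I_G(H)=\frac12\log\det(1+H)$. ∎

## 5. Proof of Theorem 1

We treat $p$ classes directly.

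**Regular priors.** Choose $\bar\gamma$ valid for all the $P_k$. Fix $\eta>0$ and a finite $\eta$-net $\mathcal T$ of $[0,\bar\gamma]$. Add $u\in(0,\eta]$ to every SNR.

For $0\le j\le N$ and $\gamma\in\mathcal T^j$, consider the following hybrid model. Each row $i\le j$ is Gaussian and has its side information increased by $\gamma_i$. The other rows are unchanged. Let $E_j(\gamma)$ be its mutual information plus $K\sum_{i\le j}d_{P(i)}(\gamma_i)$, where $P(i)$ is the original prior of row $i$. Let $V_j(u)=\min_\gamma E_j(\gamma)$.

By (F1), the mixed second derivatives of the mutual information in the $\gamma_i$ are nonpositive. Hence $E_j$ is submodular:
$$E_j(\gamma\vee\gamma')+E_j(\gamma\wedge\gamma')\le E_j(\gamma)+E_j(\gamma').$$
As in [21], the coordinatewise maximum of all minimizers is then a minimizer. By symmetry it is constant on each class.

So in computing both $V_j$ and $V_{j+1}$ we may take $(\gamma_1,\dots,\gamma_j)$ constant on classes. There are at most $|\mathcal T|^p$ such vectors. Let $\epsilon_N(j,\gamma,u)\le CN$ be the absolute error in Corollary 11 when row $j+1$ is added to the other rows of the hybrid. Then
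$$|V_{j+1}(u)-V_j(u)|\le CN\eta+\sum_{\gamma\text{ constant on classes}}\epsilon_N(j,\gamma,u).\tag{9}$$

We claim that $\max_{j,\gamma}\int_0^\eta\epsilon_N(j,\gamma,u)\,du=o(N)$. Take any sequence of pairs $(j,\gamma)$, along any subsequence of $N$. The error functions $\mathsf m_N$ of the corresponding models with $N-1$ rows are bounded and monotone in $u$. By Helly's theorem, they converge pointwise along a further subsequence. At every continuity point $u>0$ of the limit, the sequence is stable, so $\epsilon_N/N\to0$ by Corollary 11. Dominated convergence proves the claim.

Sum (9) over $j$ and average over $u$. The functions $V_0$ and $V_N$ are $CN^2$-Lipschitz in $u$, so
$$|V_0(0)-V_N(0)|\le C\eta N^2+o(N^2).$$
Here $V_0(0)=NK\,I_N^P$, and the minimum defining $V_N(0)$ is attained at a vector that is constant on classes. Letting $\eta\to0$ proves (2) with the infimum taken over $[0,\bar\gamma]^p$.

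**The range of the infimum.** Let $R=\max\lambda_{kl}+\max h_k$. Reveal all entries of $X$ but one and use Jensen's inequality. This gives
$$\partial_{\gamma_k}I_N^G(\lambda,h+\gamma)\ge\frac{N_k}{2N(1+\gamma_k+R)}.\tag{10}$$
Define $d_P^R\le d_P$ by restricting the supremum to $r\le R$. By the proof of Lemma 5, $d_P^R=d_P$ on $[0,\gamma_P(R)]$, and $d_P^R(\gamma)=i_P(R)-\frac12\log(1+\gamma+R)$ beyond that point.

By (10), the objective formed with the $d^R_{P_k}$ is nondecreasing in $\gamma_k$ for $\gamma_k\ge\gamma_{P_k}(R)$. So the infimum in (2) is attained in $\prod_k[0,\gamma_{P_k}(R)]$, and it is unchanged if each $d_{P_k}$ is replaced by $d_{P_k}^R$. This argument applies to all priors. It completes the regular case, and substituting $\gamma=\gamma_P(r)$ gives the second form of the formula.

**General priors.** Couple each $P_k$ to a regular prior $P_k'$ at $W_2$ distance at most $\varepsilon$. Then $\mathbb E(X_i\cdot X_j-X_i'\cdot X_j')^2\le4K\varepsilon^2$ for $i\ne j$. By (F2), $I_N^P$ changes by at most $C\varepsilon$, and $d^R_{P_k}$ changes by at most $\sqrt R\,\varepsilon$. Let $\varepsilon\to0$. ∎

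## 6. Proof of Theorem 2

Take $P=G$ and keep the notation $x,a,q,\Gamma$. In this section $z=Z/\sqrt N$, and $w=W/\sqrt N$ is symmetric with zero diagonal. Thus $y=\sqrt\lambda\,\mathsf s+w$, where $\mathsf s\approx xx^T$ is $xx^T$ with its diagonal replaced by $\alpha$. Set
$$R=y-\sqrt\lambda q,\qquad T=\big(1+\lambda q-\tfrac{\lambda h}\kappa aa^T\big)^{-1},\qquad Q=\begin{pmatrix}\lambda q&\sqrt{\lambda h}\,a\\\sqrt{\lambda h}\,a^T&h\end{pmatrix}.$$

Let $I^G$ be any subsequential limit of $I_N^G$. Almost every $(\lambda,h)\in(0,\infty)^2$ has two properties.

- The concave function $I^G$ is differentiable there. So the models with $N$ and with $N-1$ rows are stable.
- Along a further subsequence, the posterior covariance of the vector of all noise variables has expected squared Frobenius norm $O(N^2)$. This follows from (F1) and Fatou's lemma, since $-\partial_\lambda^2I_N^G$ and $-\partial_h^2I_N^G$ have locally bounded integrals.

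Fix such a point for Steps 1 and 2.

*Step 1: equations for the posterior means.* Let $V_i$ be the posterior covariance of $(W_{i\cdot},Z_i)\in\mathbb R^{N+K}$. By symmetry, $\mathbb E|V_i|^2\le CN$. Let $V=\frac1N\sum_iV_i$, and let $(V^{11},V^{12})$ be its first block row.

Integration by parts in $X$ under the posterior gives
$$\langle x-\sqrt\lambda wx-\sqrt hz\rangle=0,\qquad\langle(x-\sqrt\lambda wx-\sqrt hz)x^T\rangle=K/N.$$
Use $z-\langle z\rangle=-\sqrt h\,\tilde x$ and $w-\langle w\rangle\approx-\sqrt\lambda(xx^T-q)$. The two identities become
$$(\kappa-\sqrt\lambda R)a+\sqrt{\lambda/h}\,V^{12}\approx\sqrt h\,m,\qquad(\kappa-\sqrt\lambda R)q-\sqrt h\,ma^T+V^{11}\approx\alpha.\tag{11}$$

We claim that the first block row $U$ of $V-1+(1+Q)^{-1}$ satisfies $U\approx0$.

Let $\mathcal Y'$ be the observations not involving row $1$. Let $Q'$ be $\mathbb E[Q\mid\mathcal Y']$ with its first row and column set to zero. Given $\mathcal Y'$, the noiseless observations involving row $1$ have covariance $Q'$. Comparison with the linear estimator gives
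$$\mathbb E[V_1\mid\mathcal Y']\preceq1-(1+Q')^{-1}.\tag{12}$$
Multiply the SNRs involving row $1$ by $t$. By Proposition 10, the information added by this row is $\frac12\mathbb E\log\det(1+tQ')+o(N)$. It is concave in $t$, and the main term has second derivative $O(N)$ near $t=1$. So we may differentiate at $t=1$. This shows that the expected traces of the two sides of (12) differ by $o(N)$. The two sides therefore differ by $o(N)$ in expected trace norm.

Setting the observations involving row $1$ to zero changes the maps of Lemma 8 by $O(L^2)$ in mean square. So each of $q,a,y,m$ is $\approx$ its conditional expectation given $\mathcal Y'$. In particular $Q\approx Q'$. By (11), also $U\approx U'$ for some $\mathcal Y'$-measurable $U'$ whose operator norm has bounded moments. Pad $U$ and $U'$ with zero rows. Symmetry between the rows of $X$ then gives
$$\mathbb E|U|^2=\mathbb E\operatorname{Tr}U^T\big(V_1-1+(1+Q)^{-1}\big)=\mathbb E\operatorname{Tr}U'^T\big(\mathbb E[V_1\mid\mathcal Y']-1+(1+Q')^{-1}\big)+o(N)=o(N).$$

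This proves the claim, which reads $V^{11}\approx1-T$ and $V^{12}\approx\sqrt{\lambda h}\,Ta/\kappa$. Substitute these in (11), and use $T^{-1}=1+\lambda\Gamma+\frac\lambda\kappa aa^T$. We obtain
$$\big(\kappa-\sqrt\lambda R+\tfrac\lambda\kappa T\big)a\approx\sqrt h\,m,\qquad(\kappa-\sqrt\lambda R+\lambda T)\,\Gamma\approx\alpha.\tag{13}$$
With equalities, these are the critical-point equations of $\mathcal B$ in the variables $(a,\Gamma)$.

*Step 2: convexity.* Up to a constant, the two logarithmic terms of $\mathcal B$ equal $\frac12\operatorname{Tr}\varphi(Q)$, where $\varphi(s)=\log(1+s)-\alpha\log s$. For $\alpha\ge1$,
$$\varphi''(s)=\alpha s^{-2}-(1+s)^{-2}>0.$$
So $\mathcal B$ is convex. It is strongly convex on sets where $\|Q\|$ is bounded, uniformly in $N$. It diverges at infinity and at the boundary of its domain, so it has a unique minimizer $(q_*,a_*)$. (For $\lambda=0$, convexity is immediate and the minimizer is $a_*=\sqrt h\,m/\kappa$, $\Gamma_*=\alpha/\kappa$.)

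The exact form of (13) implies
$$(\kappa-\sqrt\lambda y+\lambda q_*)q_*=\alpha-1+T_*+\sqrt h\,ma_*^T.$$
Testing on a top eigenvector of $q_*$ gives $\kappa\|q_*\|\le\frac14\|y\|^2+\alpha+\sqrt h\,\|m\|\,\|q_*\|^{1/2}$. The second equation in (13) then bounds $\|\Gamma_*^{-1}\|$. So with high probability the spectrum of $Q_*$ lies in a fixed compact subset of $(0,\infty)$.

For the posterior means, (13) shows that, with high probability, $\Gamma$ has only $o(N)$ eigenvalues below some constant $c>0$. Raise these eigenvalues to $c$. The resulting point is within $o(\sqrt N)$ of $(q,a)$, and the gradient of $\mathcal B$ there is $o(\sqrt N)$. By strong convexity,
$$|q-q_*|+|a-a_*|=o(\sqrt N)\quad\text{in probability}.\tag{14}$$

*Step 3: convergence.* Let $\lambda,h>0$ be arbitrary. Modify $\varphi$ away from the spectrum of $Q_*$ so that $\varphi''$ lies between two positive constants on all of $\mathbb R$. The minimizer is unchanged. Gradient descent from $(0,0)$ now converges to it at a geometric rate independent of $N$.

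Each iterate is built from $y$ and $m$ by block operations and continuous functional calculus. So $(q_*,a_*)$ is approximated, in normalized Frobenius norm, by noncommutative polynomials in $x,w,z$ and their transposes, with coefficients independent of $N$. Normalized traces of such polynomials converge in probability to constants. Hence $\frac1N\min\mathcal B$ converges in probability to a constant, and so does its derivative
$$\partial_\lambda\frac{\min\mathcal B}N=\frac1{4\sqrt\lambda N}\operatorname{Tr}R_*(\mathsf s-q_*)+\frac1{2\lambda N}\operatorname{Tr}(1-T_*).$$
This derivative is $O(\lambda^{-1/2})$ near $0$. Its limit $b'$ therefore satisfies $b(\lambda,h)-b(0,h)=\int_0^\lambda b'$.

At the almost every point chosen above, (14) lets us compute $b'$ using the posterior means. The first trace then has expectation $o(N)$, because $R$ is a function of the data. The second has expectation
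$$\mathbb E\operatorname{Tr}V^{11}+o(N)=\lambda\,\mathbb E|\mathsf s-\langle\mathsf s\rangle|^2+o(N)=4\lambda K\,\partial_\lambda I_N^G+o(N).$$
Thus $b'=2\alpha\,\partial_\lambda I^G$ almost everywhere. Integrate from $\lambda=0$, where $I^G=\frac12\log(1+h)$. This proves the formula for almost every $h$. The bounds of Step 2 show that $b$ is locally Lipschitz in $h>0$, so the formula holds for all $h>0$. All subsequential limits therefore coincide. ∎

## 7. Proofs of Theorems 3 and 4

### Comparison with rank one

For $K=1$ and the Gaussian prior, the limit with side information $\gamma$ is [11, 18]
$$j(\lambda,\gamma)=\min_{0\le s\le1}\big\{\tfrac12\log(1+\gamma+\lambda s)+\tfrac\lambda4(1-s)^2\big\}.$$
Revealing all other columns reduces the error on a given column to its rank-one value. Integrating this inequality in $\gamma$ gives, locally uniformly,
$$I_N^G(\lambda,\gamma)-I_N^G(\lambda,0)\ge j(\lambda,\gamma)-\iota_G(\lambda)-o(1).$$
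By Lemma 5, $j(\lambda,\gamma)+d_P(\gamma)\ge\iota_P(\lambda)$. Theorem 1 therefore yields, for every $\alpha$,
$$-o(1)\le I_N^G(\lambda,0)-I_N^P(\lambda,0)\le\iota_G(\lambda)-\iota_P(\lambda)+o(1).\tag{15}$$

### Proof of Theorem 3

Write $I^G$ and $I^P$ for the limits, and set
$$\Psi(\lambda,\gamma)=I^G(\lambda,\gamma)-I^G(\lambda,0)+d_P(\gamma).$$

*Claim A. There is $\gamma_0>0$ such that $\Psi(\lambda,\gamma)>0$ for all $\lambda$ and all $0<\gamma\le\gamma_0$.*

In the Gaussian model with side information $\gamma\le1$, write $X=X_0O$, with $X_0$ Gaussian and $O$ an independent Haar orthogonal matrix. Reveal $X_0$. The posterior density of $O$ is then proportional to $e^{\operatorname{Tr}F^TO}$, with $F=\sqrt\gamma X_0^TM$.

For antisymmetric $A$, integration by parts on the group gives $\langle OA^2+OA\operatorname{Tr}(F^TOA)\rangle=0$. Summing over $A=e_\mu e_\nu^T-e_\nu e_\mu^T$ with $\mu<\nu$,
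$$(K-1)\langle O\rangle=\langle F-OF^TO\rangle .$$
So $|X_0\langle O\rangle|\le2\sqrt\gamma\,\|X_0\|^2|M|/(K-1)$. Revealing $X_0$ only reduces the error, so
$$2\,\partial_\gamma I_N^G(\lambda,\gamma)\ge1-C\gamma.\tag{16}$$

For sub-Gaussian $P$ we have $e_P(r)=1-r+O(r^2)$ [8]. Hence $i_P(r)\ge\frac12\log(1+r)-Cr^3$ for small $r$, and
$$d_P(\gamma)\ge-\frac\gamma{2(1+r)}-Cr^3.$$
Taking $r$ to be a small multiple of $\sqrt\gamma$ gives $d_P(\gamma)\ge-\frac\gamma2+c\gamma^{3/2}$ for small $\gamma$. With (16), this gives $\Psi\ge c\gamma^{3/2}-C\gamma^2$, proving the claim.

*Claim B. For $\gamma\ge\gamma_0$ and $\lambda$ in a bounded set, $\partial_\lambda\Psi\le-c$.*

In the Gaussian model, let $\sigma=X_1\cdot X_2/\sqrt K$ and $e=\mathbb E\operatorname{Var}(\sigma\mid Y)\le1$. Revealing every row but the first shows that
$$e\ge\mathbb E\,\frac{|X_2|^2/K}{1+\lambda\|X\|^2/N}\ge c .$$
With side information $\gamma_0$, we also observe $M_1\cdot M_2/\sqrt K=\gamma_0\sigma+\zeta$, where $\mathbb E[\zeta\mid X,Y]=0$ and $\mathbb E\zeta^2=1+2\gamma_0$. A linear correction of $\mathbb E[\sigma\mid Y]$ lowers the error by at least $\gamma_0^2e^2/(1+\gamma_0)^2$. More side information lowers it further. The claim follows from (F1).

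Set $\psi(\lambda)=\inf_{\gamma\ge\gamma_0}\Psi(\lambda,\gamma)$. By Theorem 1 and Claim A,
$$I^P(\lambda,0)=I^G(\lambda,0)+\min(0,\psi(\lambda)).$$
The function $\psi$ is Lipschitz, and by Claim B its slope is at most $-c$ on bounded sets. Let $\lambda_c=\sup\{\lambda:\psi(\lambda)\ge0\}$. Since $\iota_G\le\lambda/4$, (15) gives $\lambda_c\ge\lambda_1(P)$.

The statements on the mutual information follow. Those on the MMSE follow by concavity in $\lambda$. The limiting risk of the RIE depends only on the limiting joint moments of $XX^T/N$ and $W/\sqrt N$, which do not depend on $P$. So the RIE is optimal below $\lambda_c$.

By concavity in $h$, $\mathsf o(\lambda)=1-2\,\partial_h^+I^P(\lambda,0)$.

- If $\lambda>\lambda_c$, a minimizer of (2) at $h=0$ is at least $\gamma_0$. Using it as a test point for $h>0$ gives $I^P(\lambda,h)-I^P(\lambda,0)\le\frac h{2(1+\gamma_0)}$. So $\mathsf o(\lambda)\ge\gamma_0/(1+\gamma_0)$.
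- If $\lambda<\lambda_c$, the only minimizer at $h=0$ is $\gamma=0$. So minimizers $\gamma_h\le\gamma_P(\lambda+h)$ tend to $0$ with $h$. By (16), $I^P(\lambda,h)-I^P(\lambda,0)\ge\frac h2\big(1-C(\gamma_h+h)\big)$. So $\mathsf o(\lambda)=0$.

Finally, if $P$ has finite support, then $I^P$ is bounded by the entropy of $P$, while (1) is unbounded in $\lambda$, as observed in [1]. So $\lambda_c<\infty$. ∎

### Proof of Theorem 4

By the chain rule, $I(X;Y)$ is a sum over $k\le K$ of the information about one column in a model with $k$ columns. This term is nonincreasing in $k$, because an extra column acts as independent additive noise. So $I_N^P(\lambda,0)$ is nonincreasing in $K$.

Comparison with $K=1$ gives $\limsup I_N^P(\lambda,0)\le\iota_P(\lambda)$. For the lower bound, compare with $K=\lfloor\alpha N\rfloor$ and use (15). It remains to show that the limit $I^G_\alpha$ in (1) satisfies $\liminf_{\alpha\to0}I_\alpha^G\ge\iota_G$.

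Add the diagonal observations, which changes the information by $O(N)$. Then $y=\sqrt\lambda xx^T+w$, with $w$ a normalized GOE matrix. If $x'$ is an independent copy of $x$,
$$I(X;y)=\frac{\lambda N}4\mathbb E|x^Tx|^2-\mathbb E\log\mathbb E_{x'}\exp\Big(\frac{N\sqrt\lambda}2\operatorname{Tr}x'^Tyx'-\frac{N\lambda}4|x'^Tx'|^2\Big).$$
By the Sudakov–Fernique inequality and Gaussian concentration, with exponentially high probability the top eigenvalue of $y$ is at most
$$\max_{0\le s\le1}\big(2\sqrt{1-s}+\sqrt\lambda\,s\big)+C\sqrt\alpha\le\sqrt\lambda+1/\sqrt\lambda+C\sqrt\alpha .$$
The exceptional event is negligible, since the logarithm above is at most $N|y|^2/4$.

Fix $\theta>1$ and use $|x'^Tx'|^2\ge2\theta|x'|^2-\theta^2K$. For small $\alpha$ the resulting Gaussian integral converges. Since $\mathbb E|x^Tx|^2\ge K$, we obtain
$$I^G_\alpha\ge\frac\lambda4(1-\theta^2)+\frac12\int\log(1+\lambda\theta-\sqrt\lambda\,s)\,\nu(ds).$$
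Let $\alpha\to0$, so that $\nu$ tends to the semicircle law, and then let $\theta\downarrow1$. The right side tends to $\lambda/4$ if $\lambda\le1$, and to $\frac12\log\lambda+\frac1{4\lambda}$ if $\lambda\ge1$. This is $\iota_G(\lambda)$. ∎
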